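\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.1in,right=1.1in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\D}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\un}{\underline}
\allowdisplaybreaks

\title[Rigidity for the critical Lane--Emden system]{Rigidity for the critical Lane--Emden system on complete manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the critical Lane--Emden system has a positive solution on a complete manifold with nonnegative Ricci curvature, then the manifold is $\R^n$ and the solution is radial. Nothing is assumed about the energy, the behavior at infinity or the volume growth. The proof rests on a sharp differential inequality for the Green potentials of level sets.
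\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the system
\begin{equation}\label{sys}
-\Delta u=v^p,\qquad -\Delta v=u^q,\qquad u,v>0\quad\text{in }M.
\end{equation}
Here $M$ is a complete connected Riemannian manifold without boundary, of dimension $n\ge3$ and with $\Ric\ge0$. The exponents $p,q>0$ lie on the critical hyperbola
\begin{equation}\label{crit}
\frac1{p+1}+\frac1{q+1}=\frac{n-2}{n}.
\end{equation}

If $p=q$, the system reduces to $-\Delta u=u^{\frac{n+2}{n-2}}$, whose positive solutions in $\R^n$ were classified by Caffarelli, Gidas and Spruck \cite{CGS}. On manifolds one uses instead the differential identity of Obata \cite{Ob} and Gidas and Spruck \cite{GS}. In this way it was shown in \cite{CM,FMM,CFP}, in low dimensions or under conditions at infinity, that a solution exists only when $M=\R^n$. The scalar problem, including the $p$-Laplacian, is also the subject of the recent preprint \cite{pL}. If $p=1$, the system is a fourth order equation, and identities for it were found in \cite{MWW,LWZ}.

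The same method has been successful for the equation $-\Delta v=v^p|\nabla v|^q$ studied by Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron \cite{BGV}. Ma and Wu \cite{MW} fitted a differential identity to its explicit radial solutions and obtained the optimal Liouville theorem for $q\le\frac1{n-1}$. Wu, Yan and Zhu \cite{WYZ1,WYZ2} have since treated the remaining exponents and the critical case.

All these equations have an explicit solution at the critical exponent, which tells us what identity to look for. For general $(p,q)$ the system \eqref{sys} has a radial solution in $\R^n$ \cite{Lions}, but no formula for it is known. Even the Euclidean theory is very recent. After the work of Mitidieri \cite{Mi}, Souplet \cite{So} and many others, nonexistence in $\R^n$ below the hyperbola was proved in the preprint \cite{OAI}. Building on that method, Guo, Hu, Peng and Yuan obtained the following result.

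\begin{theorem}[Theorem 1.1 in \cite{GHPY}]\label{thmE}
Let $M=\R^n$ and assume \eqref{crit}. Then every $C^2$ solution of \eqref{sys} is a translation and dilation of the radial ground state.
\end{theorem}

The proofs in \cite{OAI,GHPY} slice level sets along parallel lines and use the explicit Newton kernel, so they are confined to flat space. This leaves the question of which manifolds with $\Ric\ge0$ carry a solution. We answer it for all dimensions and all points of the hyperbola.

\begin{theorem}\label{main}
Assume \eqref{crit}. If \eqref{sys} has a $C^2$ solution, then $M$ is isometric to $\R^n$, and $u$ and $v$ are radial about a common point.
\end{theorem}

The proof does not use Theorem \ref{thmE}. Since the radial solution is unique up to dilation \cite[Section 2]{GHPY}, it gives a new proof of that theorem. The case $p=1$ reads as follows.

\begin{theorem}\label{four}
Let $n\ge5$, and let $u\in C^4(M)$ satisfy $u>0$, $\Delta u\le0$ and $\Delta^2u=u^{\frac{n+4}{n-4}}$. Then $M$ is isometric to $\R^n$, and $u=c_n\big(\frac{\lambda}{\lambda^2+|x-x_0|^2}\big)^{\frac{n-4}2}$ for some $\lambda>0$ and $x_0\in\R^n$.
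\end{theorem}

The new idea is to apply the Bochner formula to the potentials of the level sets of the solution, rather than to the solution itself. Let $G$ be the Green function of $M$ and $\tau_E$ the torsion function of a set $E$. We show that any two bounded open sets satisfy
\begin{equation}\label{idea}
\int_F\tau_E+\int_E\tau_F\le\frac{n-2}{n}\int_E\int_FG(x,y)\,dy\,dx .
\end{equation}
Equality holds for concentric Euclidean balls of any two radii, so no explicit solution is needed. Integrating \eqref{idea} over the level sets of $u$ and $v$ gives a Pohozaev inequality with a nonnegative defect, and most of the work is to prove that this defect vanishes.

The comparison of the two sources layer by layer comes from \cite{OAI}. The general plan of a defect, an isolation theorem and a doubling argument is that of \cite{GHPY}, although each step has to be carried out differently here. We also use the $P$-function of Weinberger \cite{We}, a two-point maximum principle in the spirit of \cite{AC}, and ideas from the almost rigidity theory of Cheeger and Colding \cite{CC}.

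Section \ref{s2} contains the differential inequality, and Section \ref{s3} the integral inequality for solutions. In Section \ref{s4} we show that solutions with small defect are almost radial. Section \ref{s5} gives conditions on a single annulus which force decay at infinity. The theorems are proved in Section \ref{s6}.

\section{Differential inequality}\label{s2}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n,p,q$. When the center of the balls $B_r$ is understood, we write $d$ for the distance to it and $\un\zeta(r)=\min_{\overline{B_r}}\zeta$.

We use the Laplacian and Bishop--Gromov comparison theorems, the Poincar\'e inequality on balls, the Cheng--Yau estimate, and the cut-off functions of \cite{CC}, which satisfy $r|\nabla\chi|+r^2|\Delta\chi|\le C$. We also use the following standard consequences of $\Ric\ge0$; see \cite{Li,SC}, and \cite{Ji} for the gradient bound. If $\zeta\ge0$ in $B_{2r}$, then
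\begin{align}
\fint_{B_r}\zeta+r^2\fint_{B_r}(-\Delta\zeta)&\le C\inf_{B_r}\zeta\qquad\text{if }\Delta\zeta\le0,\label{F1}\\
\sup_{B_r}\zeta&\le C\fint_{B_{2r}}\zeta\qquad\text{if }\Delta\zeta\ge0,\label{F2}\\
\sup_{B_r}(\zeta+r|\nabla\zeta|)&\le C\inf_{B_r}\zeta+Cr^2\sup_{B_{2r}}|\Delta\zeta|.\label{F3}
\end{align}
In particular, if $\zeta\ge0$ is superharmonic in $M$ and $B'\subset B_R$ is a ball of radius $r$, then $\inf_{B'}\zeta\le C(R/r)^n\un\zeta(R)$. This will be used without comment.

Since $u$ is a nonconstant positive superharmonic function, $M$ is noncompact and has a minimal positive Green function $G$. By Li and Yau \cite{LY},
\begin{equation}\label{F4}
c\int_{d(x,y)}^\infty\frac{s\,ds}{|B_s(x)|}\le G(x,y)\le C\int_{d(x,y)}^\infty\frac{s\,ds}{|B_s(x)|}.
\end{equation}
We write $G\phi=\int G(\cdot,y)\phi(y)\,dy$ and $\langle\phi,\psi\rangle=\int_M\phi\psi$. For a bounded open set $E$, let $\tau_E\in H^1_0(E)$ solve $-\Delta\tau_E=1$ in $E$, and extend it by zero. It increases with $E$, and $\tau_E\le G1_E$. The Laplacian comparison theorem gives
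\begin{equation}\label{F5}
\frac{r^2-d^2}{2n}\le\tau_{B_r}\le Cr^2 .
\end{equation}
For the upper bound, a barrier is built from $d(x_1,\cdot)^{1-n}$ with $x_1\in\partial B_{2r}$.

\begin{lemma}\label{grad}
If $W$ is a bounded open set and $w=G1_W$, then $|\nabla w|^2\le\frac{n-2}{n}w$ in $M$.
\end{lemma}

\begin{proof}
By approximation in $C^1_{loc}$ we may take $w=G\phi$, where $0\not\equiv\phi\in C_c^\infty(M)$ and $0\le\phi\le1$. Fix $k>\frac{n-2}2$. We claim that
\[
\Phi(x,y,\vartheta):=w(x)-\vartheta^kw(y)-\frac{d(x,y)^2}{2n(\vartheta-1)}\le0\qquad\text{for }x,y\in M,\ \vartheta>1 .
\]
The lemma follows by taking $\vartheta=1+\varepsilon$ and $y=\exp_x(-n\varepsilon\nabla w(x))$, and letting $\varepsilon\to0$ and then $k\to\frac{n-2}2$.

Consider a set $\{\Phi\ge\varepsilon\}$ with $\varepsilon>0$, and let the constants depend on $w$ and $\varepsilon$. On this set $x$ is bounded, because $w\to0$ at infinity. Also $d(x,y)^2\le C(\vartheta-1)$ and $\vartheta^kw(y)\le C$, while $w(y)\ge c\vartheta^{-\frac{n-2}2}$ by \eqref{F4}. Hence $\vartheta$ and $y$ are bounded, and $\vartheta$ stays away from $1$. So if the claim fails, $\Phi$ attains a positive maximum at some $(x,y,\vartheta)$, and $x\ne y$.

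Let $\gamma:[0,\ell]\to M$ be a minimizing unit speed geodesic from $x$ to $y$. Let $e_1,\dots,e_n=\gamma'$ be a parallel orthonormal frame, and put $r=\ell/(\vartheta-1)$. For $i<n$ use the curves $\gamma_\varepsilon(t)=\exp_{\gamma(t)}(\varepsilon(1+t/r)e_i)$, and bound the squared distance between their ends by $\ell\int|\gamma_\varepsilon'|^2$. The second variation formula and $\Ric\ge0$ give
\begin{equation}\label{tang}
\sum_{i<n}\big(w_{ii}(x)-\vartheta^{k+2}w_{ii}(y)\big)\le\frac{n-1}{n}(\vartheta-1).
\end{equation}
Next, the function
\[
(\varepsilon_1,\varepsilon_2,\vartheta')\mapsto w(\gamma(-\varepsilon_1))-\vartheta'^{\,k}w(\gamma(\ell+\varepsilon_2))-\frac{(\ell+\varepsilon_1+\varepsilon_2)^2}{2n(\vartheta'-1)}
\]
has a local maximum at $(0,0,\vartheta)$. Its first derivatives give $\vartheta^kw_n(y)=-\frac rn$ and $k\vartheta^{k-1}w(y)=\frac{r^2}{2n}$. Its second derivative in the direction $(1,\vartheta,2\vartheta/r)$ then gives
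\[
w_{nn}(x)-\vartheta^{k+2}w_{nn}(y)+\frac{4k\vartheta}{n}-\frac{2(k-1)\vartheta}{n}-\frac{\vartheta-1}{n}\le0 .
\]
Adding \eqref{tang}, we get
\[
-\phi(x)+\vartheta^{k+2}\phi(y)\le\vartheta-1-\frac{2(k+1)}{n}\vartheta<-1,
\]
which contradicts $0\le\phi\le1$.
\end{proof}

\begin{proposition}\label{pair}
Let $E,F$ be bounded open sets. Put $I=E\cap F$, $W=E\cup F$, $w=G1_W$ and
\[
Z=\frac{n-2}{n}w-|\nabla w|^2-\tau_W .
\]
Then $Z\ge0$,
\begin{equation}\label{boch}
-\Delta Z=2\big|\nabla^2w+\tfrac1n\Id\big|^2+2\Ric(\nabla w,\nabla w)\quad\text{in }W,
\end{equation}
and
\begin{equation}\label{TS}
\int_F\tau_E+\int_E\tau_F+\int_I\big(Z+|\nabla w-\nabla\tau_I|^2\big)\le\frac{n-2}{n}\langle1_E,G1_F\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Since $\Delta w=-1$ in $W$, \eqref{boch} is the Bochner formula. Lemma \ref{grad} says that $Z\ge-\tau_W$. So the negative part of $Z$ lies in $H_0^1(W)$, and $Z\ge0$ by the maximum principle.

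The function $\tau_E+\tau_F-\tau_W-\tau_I$ is harmonic in $I$ and is at most $\min(\tau_E,\tau_F)\in H_0^1(I)$. Hence it is nonpositive in $I$. Moreover $\int\nabla w\cdot\nabla\tau_I=\int\tau_I=\int|\nabla\tau_I|^2$, so
\[
\int_I\tau_I+\int_I|\nabla w-\nabla\tau_I|^2=\int_I|\nabla w|^2 .
\]
Thus the left side of \eqref{TS} is at most $\int_I(\tau_W+|\nabla w|^2+Z)=\frac{n-2}{n}\langle1_I,G1_W\rangle$. Finally, by the symmetry of $G$,
\[
\langle1_I,G1_W\rangle=\langle1_E,G1_F\rangle-\langle1_{E\setminus F},G1_{F\setminus E}\rangle\le\langle1_E,G1_F\rangle.\qedhere
\]
\end{proof}

\section{Integral inequality}\label{s3}

From now on $(u,v)$ solves \eqref{sys} and \eqref{crit} holds. We may assume $p\le q$. Put
\[
f=v^p,\quad g=u^q,\quad a=\frac1{q+1},\quad b=\frac1{p+1},\quad\alpha=na,\quad\beta=nb,\quad\sigma=\frac{p+1}{q+1}\le1 .
\]
Then $pq>1$, $\alpha+\beta=n-2$, $p\beta=\alpha+2$ and $q\alpha=\beta+2$. Dividing distances by $r$ and replacing $(u,v)$ by $(r^\alpha u,r^\beta v)$ preserves all our assumptions. We call this \emph{rescaling by $r$}. The volume ratio $\theta(z,r)=r^{-n}|B_r(z)|$ is nonincreasing in $r$.

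\begin{lemma}\label{basic}
For every center and every $r>0$,
\[
cr^2\un v(r)^p\le\un u(r)\le Cr^{-\alpha},\qquad cr^2\un u(r)^q\le\un v(r)\le Cr^{-\beta}.
\]
Moreover $u=Gf$, $v=Gg$ and $au^{q+1}\le bv^{p+1}$.
\end{lemma}

\begin{proof}
The lower bounds follow from \eqref{F1}, and they imply the upper bounds because $pq>1$. The function $u-Gf$ is nonnegative and harmonic, hence constant, and it vanishes because $\inf u=0$. In the same way $v=Gg$.

The last inequality is due to Souplet \cite{So} in $\R^n$. Let $\zeta=u-\sigma^{-a}v^\sigma$. Where $\zeta>0$ we have $\Delta\zeta\ge-v^p+\sigma^{1-a}v^{\sigma-1}u^q\ge0$. So $\zeta_+$ is subharmonic, and \eqref{F2} and \eqref{F1} give $\sup_{B_r}\zeta_+\le C\un u(2r)\to0$.
\end{proof}

\begin{lemma}\label{test}
Let $\Omega$ be a bounded open set and $E=\{u>s\}\cap\Omega$. Let $H\in H^1(\Omega)$ be nonnegative and superharmonic, with $H\ge u-s$ on $\partial\Omega$ in the Sobolev sense. Then
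\[
\int_E(u-s)\le\langle\tau_E,f\rangle+\int_EH .
\]
The same holds for $v$, with $g$ in place of $f$.
\end{lemma}

\begin{proof}
The function $\zeta=(u-s-H)_+$ belongs to $H_0^1(E)$ and satisfies $-\Delta\zeta\le f$ in $E$. Test this inequality with $\tau_E$.
\end{proof}

For a bounded open set $\Omega$, apply Proposition \ref{pair} to $E_s=\{u>s\}\cap\Omega$ and $F_t=\{v>t\}\cap\Omega$. We define the \emph{defect}
\[
\D(\Omega)=\int_0^\infty\!\!\int_0^\infty\!\!\int_{E_s\cap F_t}\big(Z+|\nabla w-\nabla\tau_{E_s\cap F_t}|^2\big)\,dx\,d(s^q)\,d(t^p),
\]
where $w$ and $Z$ belong to $W=E_s\cup F_t$. Let $\D_K(\Omega;z,r)$ be the part of this integral where
\[
x\in B_{Kr}(z),\qquad K^{-1}\le r^\alpha s\le K,\qquad K^{-1}\le r^\beta t\le K .
\]
The defect and the volume ratio are invariant under rescaling.

\begin{proposition}\label{poho}
Let $s_0=\max_{\partial\Omega}u$ and $t_0=\max_{\partial\Omega}v$. Then
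\begin{equation}\label{P1}
\D(\Omega)+a\langle g1_\Omega,G(f1_{\Omega^c})\rangle+b\langle f1_\Omega,G(g1_{\Omega^c})\rangle\le(as_0^{q+1}+bt_0^{p+1})|\Omega| .
\end{equation}
If $\Omega=B_\rho(o)$ and $R\le\rho-\eta<\rho\le2R$, then for some $n_0=n_0(n)\ge n$,
\begin{equation}\label{P2}
\D(\Omega)\le C\int_{B_\rho\setminus B_{\rho-\eta}}\min(v,t_0)^{p+1}+C(R/\eta)^{n_0}\theta(o,R).
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{test} to $E_s$ with a function $H_s$, and integrate against $d(s^q)$. Since $f1_\Omega=\int1_{F_t}\,d(t^p)$, we obtain
\[
a\int_\Omega ug\le\iint\Big(\int_{F_t}\tau_{E_s}\Big)d(s^q)\,d(t^p)+\int\Big(\int_{E_s}H_s\Big)d(s^q).
\]
Add the analogous inequality for $v$ and use \eqref{TS}. The double integrals together are at most $(a+b)\langle g1_\Omega,G(f1_\Omega)\rangle-\D(\Omega)$. As $u=Gf$ and $v=Gg$, the left side of \eqref{P1} is therefore at most $\int(\int_{E_s}H_s)\,d(s^q)$ plus the analogous term for $v$. The choice $H_s=(s_0-s)_+$ gives \eqref{P1}.

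For \eqref{P2}, let $H\le u$ be the harmonic function in $\Omega$ with $H-u\in H_0^1(\Omega)$. Take $H_s=\min(H,s_0)$ for $s<s_0$, and $H_s=0$ for $s\ge s_0$. Then
\[
\int\Big(\int_{E_s}H_s\Big)d(s^q)\le\int_{B_\rho\setminus B_{\rho-\eta}}\min(u,s_0)^{q+1}+\int_{B_{\rho-\eta}}Hg .
\]
The first integrand is at most $C\min(v,t_0)^{p+1}$ by Lemma \ref{basic}. The Cheng--Yau estimate gives $H\le C(R/\eta)^{n_0}\un u(R)$ in $B_{\rho-\eta}$, and \eqref{F1} gives $\int_{B_{2R}}g\le C|B_R|R^{-2}\un v(R)$. Since $\un u(R)\un v(R)\le CR^{2-n}$, the second integral has the required bound. The term for $v$ is treated in the same way.
\end{proof}

\section{Radial limits}\label{s4}

Let $z_j\in M$, $r_j>0$ and $K_j\to\infty$. Let $\Omega_j\supset B_{K_jr_j}(z_j)$ be bounded open sets with
\begin{equation}\label{small}
\D_{K_j}(\Omega_j;z_j,r_j)/\theta(z_j,r_j)\to0 .
\end{equation}
Denote by $(M_j,u_j,v_j)$ the rescaling by $r_j$, and by $\mm_j$ the volume of $M_j$ normalized by $\mm_j(B_1(z_j))=1$. A subsequence of $(M_j,\mm_j,z_j)$ converges, in the pointed measured Gromov--Hausdorff sense, to a proper geodesic space $(X,\mm,z)$ with a doubling measure \cite{CC2}. We identify points of $X$ with approximating points of $M_j$. All derivatives below are taken on $M_j$.

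\begin{proposition}\label{limit}
Assume \eqref{small} and one of the following conditions, with constants independent of $j$.
\begin{itemize}
\item[(i)] $v_j(z_j)\ge c_0>0$, and $\limsup_j\sup_{B_r(z_j)}v_j<\infty$ for every $r$.
\item[(ii)] For some $\varepsilon_j\to0$ we have $c_0r^{-\beta}\le\un v_j(r)$ for $r\ge\varepsilon_j$, and $v_j\le c_0^{-1}d^{-\beta}$ outside $B_{\varepsilon_j}$. The center here is $z_j$.
\end{itemize}
Then there are $x_0\in X$ and positive nonincreasing functions $U,V$ with the following properties, where $\rho=d(x_0,\cdot)$. Along a subsequence, $u_j\to U(\rho)$ and $v_j\to V(\rho)$ locally uniformly in $X$ in case {\rm(i)}. In case {\rm(ii)}, $x_0=z$ and the convergence holds in $X\setminus\{z\}$. Moreover, $\mm(B_r(x_0))$ is proportional to $r^n$, and
\[
\liminf_{r\to\infty}r^\beta V(r)=0 .
\]
\end{proposition}

\begin{proof}
Integrals are taken with respect to $\mm_j$, and constants may depend on the data of the proposition. By \eqref{F1}, \eqref{F3} and Lemma \ref{basic}, $u_j$ and $v_j$ are uniformly bounded below by a positive constant on each ball. A subsequence converges locally uniformly, away from $z$ in case (ii), to $u_\infty,v_\infty$, and $\inf u_\infty=0$. In case (ii) we have $\un u_j(r)\ge cr^{-\alpha}$ for $r\ge\varepsilon_j$, so $u_\infty$ extends continuously by $u_\infty(z)=+\infty$.

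\emph{Step 1: choice of a low level set.} By \eqref{small}, Fubini's theorem and a diagonal argument, we can choose $t_j\to0$ and a subsequence such that, for almost every $s>0$ and every $r$,
\begin{equation}\label{vanish}
\int_{E_s\cap B_r(z_j)}\big(Z_j+|\nabla w_j-\nabla\tau_{E_s}|^2\big)\to0 .
\end{equation}
Here $E_s=\{u_j>s\}\cap\Omega_j$, and $w_j,Z_j$ belong to $W_j=\{v_j>t_j\}\cap\Omega_j$. We have used that $E_s\subset W_j$ for large $j$, by Lemma \ref{basic}. Any fixed ball lies in $W_j$ for large $j$.

\emph{Step 2: the limit of $w_j$.} Take $s$ so small that $B_1(z_j)\subset E_s$. Then $\inf_{B_1}Z_j\to0$, and \eqref{boch} and \eqref{F1} show that $\nabla^2w_j+\frac1n\Id\to0$ in $L^2$ on every ball.

Since $\tau_{E_s}\le G1_{E_s}\le s^{-q}v_j$, \eqref{F3} bounds $\nabla\tau_{E_s}$ on a small ball in $B_1$ away from $z$. By \eqref{vanish}, $|\nabla w_j|$ is bounded in $L^2$ there, and hence on every ball by the Poincar\'e inequality. As $|\nabla w_j|^2$ is subharmonic, it is locally uniformly bounded.

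Subtract a constant from $w_j$ so that $P_j=|\nabla w_j|^2+\frac2nw_j$ has mean zero on $B_1$. Since $\nabla P_j=2(\nabla^2w_j+\frac1n\Id)\nabla w_j$, we get $P_j\to0$ in $L^2$ on every ball. Also $P_j$ is subharmonic, so $P_j\le o(1)$ on every ball by \eqref{F2}. Therefore a subsequence of $w_j$ converges locally uniformly to $-\rho^2/2n$, where $\rho\ge0$ is $1$-Lipschitz. Moreover $|\nabla w_j|^2-\rho^2/n^2\to0$ in $L^2$ on every ball.

Let $\varkappa>0$ be small, let $x_0$ minimize $\rho+\varkappa\,d(z,\cdot)$, and put $\rho_0=\rho(x_0)$. In $B_{2r}(x_0)$ we have $\rho\ge\rho_0-2\varkappa r$, so $w_j\le w_j(x_0)+2\varkappa r\rho_0/n+o(1)$ there. By \eqref{F3}, $|\nabla w_j|\le C(\varkappa\rho_0+r)+o(1)$ in $B_r(x_0)$, with $C=C(n)$. Hence $\rho_0-r\le Cn(\varkappa\rho_0+r)$. Taking $Cn\varkappa<1$ and letting $r\to0$, we find $\rho_0=0$.

The function $d(x_0,\cdot)^2+2nw_j$ is superharmonic. It is at least $-o(1)$ on every ball, and it is $o(1)$ at $x_0$. By \eqref{F1} it tends to zero. Thus $\rho=d(x_0,\cdot)$.

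\emph{Step 3: $u_\infty$ is radial.} Fix $s$ for which \eqref{vanish} holds, and let $D$ be a component of $\{u_\infty>s\}$. Write $\tau_j=\tau_{E_s}$. On compact subsets of $D$ the function $\tau_j-w_j$ is harmonic, and its gradient tends to zero. So along a subsequence $\tau_j\to(r_D^2-\rho^2)/2n$ in $D$, for a constant $r_D$. The limit is positive by \eqref{F5}, so $D\subset\{\rho<r_D\}$.

Let $y\in\partial D$. There are points $x'$ arbitrarily close to $y$ with $u_\infty(x')<s$. Otherwise \eqref{F1}, applied to $u_j-s+o(1)$, would give $v_\infty=0$ near $y$. Near such a point $x'$ we have $\tau_j=0$ for large $j$. By \eqref{vanish}, on each fixed ball near $y$ the mean of $|\nabla\tau_j|^2$ is at most $C+o(1)$, with $C$ independent of the ball. Compare the means of $\tau_j$ over dyadic balls about $x\in D$ and about $x'$, using the Poincar\'e inequality. This gives $r_D^2-\rho(x)^2\le C\,d(x,x')$. Letting $x,x'\to y$, we get $\rho(y)=r_D$.

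So $D$ is open and relatively closed in the connected set $\{\rho<r_D\}$, and equals it. Hence $\{u_\infty>s\}$ is a ball about $x_0$ or is empty, for almost every $s$. It follows that $u_\infty=U(\rho)$ with $U$ nonincreasing. In case (ii) this forces $x_0=z$.

\emph{Step 4: the radial equations.} Put $\mathcal L\phi=\phi''+\frac{n-1}{r}\phi'$. Let $\phi\in C_c^\infty([0,\infty))$ be constant near $0$. Define $\phi_j=\phi\big(\sqrt{(-2nw_j)_+}\big)$ on a large ball, and $\phi_j=0$ outside. By Step 2, $\Delta\phi_j-\mathcal L\phi(\rho)\to0$ in $L^2$.

Since $\int\Delta\phi_j=0$ and $\mm$ has no atoms, the image of $\mm$ under $\rho$ is a multiple of $r^{n-1}dr$. Testing the equation of $u_j$ with $\phi_j$ gives $-\mathcal LU=\bar f$ on $(0,\infty)$. Here $\bar f$ is the conditional mean of $v_\infty^p$ given $\rho$, which is locally bounded.

Now let $\chi_j\to\chi$ be cut-off functions, with bounded gradient and Laplacian, of a small ball away from $x_0$. For $\phi$ as above,
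\[
\int\chi_jv_j^p=-\int u_j\Delta\chi_j=-\int\chi_j\Delta\phi_j+O\Big(\sup_{\operatorname{supp}\chi}|U(\rho)-\phi(\rho)|\Big)+o(1).
\]
Let $j\to\infty$, and then approximate $U$ by $\phi$ in $W^{2,1}_{loc}$. We get $\int\chi\,(v_\infty^p-\bar f(\rho))\,d\mm=0$. By Lebesgue's differentiation theorem, $v_\infty=V(\rho)$ almost everywhere, where $V^p=\bar f$. The equation of $v_j$ gives $-\mathcal LV=U^q$. So $V$ is continuous, $v_\infty=V(\rho)$ everywhere off $x_0$, and
\[
-\mathcal LU=V^p,\qquad-\mathcal LV=U^q\qquad\text{on }(0,\infty).
\]
Letting $\phi$ approach $1_{[0,r]}$ in the tested equations, we also get
\begin{equation}\label{mass}
\fint_{B_r(x_0)}v_j^p\to-\frac nrU'(r),\qquad\fint_{B_r(x_0)}u_j^q\to-\frac nrV'(r).
\end{equation}
In particular $V$ is nonincreasing. By Lemma \ref{basic}, $cr^2V^p\le U\le Cr^{-\alpha}$ and $V\le Cr^{-\beta}$.

\emph{Step 5: decay.} A nonincreasing Euclidean radial potential, composed with $d(x_0,\cdot)$, is a subsolution on $M_j$ by Laplacian comparison. Applying this to compactly supported sources below $V^p1_{(r,\infty)}$, we find that on $B_r(x_0)$
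\[
G\big(v_j^p1_{B_r(x_0)^c}\big)\ge\frac1{n-2}\int_r^\infty sV^p\,ds-o(1)=U(r)+\frac{rU'(r)}{n-2}-o(1).
\]
The same holds with the components exchanged. Insert these bounds and \eqref{mass} into \eqref{P1} with $\Omega=B_r(x_0)$. In the limit,
\begin{equation}\label{sign}
-\alpha UV'-\beta U'V-rU'V'\le r\,(aU^{q+1}+bV^{p+1})\qquad\text{for all }r>0 .
\end{equation}

Suppose that $\liminf_{r\to\infty}r^\beta V>0$. Then $\ell=\liminf_{r\to\infty}r^\alpha U$ is positive. Rescale along radii which realize $\ell$, and pass to the limit. We obtain a solution of the radial equations, still called $(U,V)$, which satisfies \eqref{sign} and
\[
U(r)\ge\ell r^{-\alpha},\qquad U(1)=\ell,\qquad V(r)\le Cr^{-\beta}.
\]
At $r=1$ we have $U'=-\alpha U$, so the left side of \eqref{sign} equals $\alpha\beta UV$. Note that $-\mathcal Lr^{-\alpha}=\alpha\beta r^{-\alpha-2}$ and $-\mathcal Lr^{-\beta}=\alpha\beta r^{-\beta-2}$. The minimum of $U-\ell r^{-\alpha}$ at $r=1$ therefore gives $V^p\le\alpha\beta U$ there.

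The function $V-\ell^qr^{-\beta}/(\alpha\beta)$ is $\mathcal L$-superharmonic and is $O(r^{-\beta})$, with $0<\beta<n-2$. Adding $\varepsilon(1+r^{2-n})$ and using the maximum principle, we see that it is nonnegative. So $U^q\le\alpha\beta V$ at $r=1$. Hence the right side of \eqref{sign} is at most $\frac{n-2}{n}\alpha\beta UV$ at $r=1$, a contradiction.
\end{proof}

\section{Conditions for decay}\label{s5}

The next result says that if the solution looks like the tail of a bubble on one long annulus, then it decays at infinity. In particular there is no further concentration anywhere outside.

\begin{proposition}\label{iso}
There are $\Lambda>2$ and $\delta>0$, depending only on $n,p,q$, with the following property. Suppose that for some center $z$
\begin{gather}
\un v(1)\le\delta,\qquad\un v(r)\ge\tfrac12r^{-\beta}\un v(1)\quad\text{for }\Lambda^{-1}\le r\le1,\label{N1}\\
u\le2\un u(d),\qquad v\le2\un v(d)\qquad\text{where }\Lambda^{-1}\le d\le2 .\label{N2}
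\end{gather}
Then $|B_r|\max_{\partial B_r}v^{p+1}\to0$ as $r\to\infty$.
\end{proposition}

\begin{proof}
We shall choose large constants $L,\Lambda,\Gamma$ and then a small $\delta$, in this order. The constants $c,C$ depend on none of them, and $c_L,C_L$ depend on $L$. Since $pq>1$, we have $q\sigma>1$ and $(n-2)q\sigma>n$. Fix $0<\omega<n-2$ with $\omega q\sigma>n$. Put
\[
\delta_0=\un v(1),\qquad m=\int_{B_1}g,\qquad\gamma(r)=\int_r^\infty\frac{s\,ds}{|B_s|}\ge\frac{cr^2}{|B_r|}.
\]
By \eqref{N1}, $v\ge3\delta_0$ on a ball of fixed radius. Lemma \ref{test}, with $\Omega=B_1$, level $2\delta_0$ and $H=0$, together with \eqref{F5} and \eqref{F1}, gives
\begin{equation}\label{m}
c\,\delta_0|B_1|\le m\le C\delta_0|B_1| .
\end{equation}
We argue by continuity. Assume that for some $R_1\ge1$
\begin{equation}\label{boot}
\un v(r)\le\Gamma\delta_0r^{-\omega}\qquad\text{for }1\le r\le R_1 .
\end{equation}
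We will improve $\Gamma$ to a constant $C_L$. By \eqref{N2}, \eqref{m}, \eqref{boot} and $u\le Cv^\sigma$,
\begin{equation}\label{eps}
\begin{aligned}
|B_r|\,\un u(r)^q&\le\varepsilon m\,r^{n-\omega q\sigma}&&\text{for }1\le r\le R_1,\\
|B_1|\,u^q&\le\varepsilon m&&\text{where }\Lambda^{-1}\le d\le2 .
\end{aligned}
\end{equation}
Here $\varepsilon=C(\Gamma,\Lambda)\delta^{q\sigma-1}$ is as small as we like.

\emph{Step 1: truncation of the sources.} Let $R$ minimize $e(r)=|B_r|\,\un u(r)^{q+1}$ on $[1,R_1]$. For a constant $C_0\ge2$, define $\kappa=\infty$ in $B_1$, $\kappa=C_0\un u(d)$ in $B_R\setminus B_1$, and $\kappa=0$ outside $B_R$. Put
\[
\tilde g=\min(u,\kappa)^q,\qquad\tilde v=G\tilde g,\qquad\tilde f=f1_{B_2}+\tilde v^p1_{B_2^c},
\]
\[
h=v-\tilde v=G(g-\tilde g),\qquad k=G(f-\tilde f).
\]
The functions $h,k$ are nonnegative and superharmonic, and $h$ is harmonic in $B_1$. By \eqref{F4}, $\tilde v\ge cm\gamma(\max(d,1))$. We claim that, for a suitable $C_0=C_0(n,p,q)$,
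\begin{equation}\label{own}
\tilde v\le C\un v(d),\qquad u-k\le C_0\un u(d)\qquad\text{where }d\ge1 .
\end{equation}

Let $d(x)=r$. If $1\le r\le2$, the first bound follows from \eqref{N2}. If $r\ge2$, then \eqref{eps} and \eqref{F1} give, in $B_{r/4}(x)$,
\[
r^2\tilde g\le CC_0^q\,\varepsilon\,mr^2/|B_r|\le\un v(r).
\]
So the first bound follows from \eqref{F3}, with $C$ independent of $C_0$. Consequently, for every $r\ge1$, we have $r^2\tilde f\le Cr^2\un v(r)^p\le C\un u(r)$ in $B_{r/4}(x)$. Applying \eqref{F3} to $u-k=G\tilde f\le u$ gives the second bound, and fixes $C_0$.

\emph{Step 2: the equation of $u$.} Write $\{\kappa>s\}=B_{r(s)}$, so that $1\le r(s)\le R$. In this proof put
\[
E_s=\{u>s\}\cap B_{r(s)},\qquad T=\int_0^\infty\tau_{E_s}\,d(s^q),\qquad\xi=a\tilde v-T .
\]
Then $\tilde g=\int1_{E_s}\,d(s^q)$. Hence $0\le T\le\tilde v$ and $|\xi|\le\tilde v$.

Apply Lemma \ref{test} with $\Omega=B_{r(s)}$ and the following choices of $H$.
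\begin{itemize}
\item If $s\ge C_0\un u(1)$, then $r(s)=1$, and we take $H=0$ by \eqref{N2}.
\item If $C_0\un u(R)\le s<C_0\un u(1)$, then $s=C_0\un u(r(s))$, and we take $H=k$ by \eqref{own}. By \eqref{F1}, $\int_{E_s}H\le C|B_{r(s)}|\,\un k(1)$. By \eqref{eps}, the integral of $|B_{r(s)}|\,d(s^q)$ over these $s$ is at most $C\varepsilon m$.
\item If $s<C_0\un u(R)$, we take $H=u$. Then $\int_{E_s}H\le C|B_R|\,\un u(R)$.
\end{itemize}
Since $\int\big(\int_{E_s}(u-s)\big)d(s^q)\ge a\langle u,\tilde g\rangle=a\langle\tilde v,f\rangle$, we obtain
\begin{equation}\label{A}
\langle\xi,f\rangle\le C\varepsilon m\,\un k(1)+Ce(R).
\end{equation}

We also need a better bound for $T$. For $1\le r\le R$, \eqref{eps} gives
\[
\int_0^{C_0\un u(r)}r(s)^2\,d(s^q)=C_0^q\Big(r^2\un u(r)^q+2\int_r^R r'\un u(r')^q\,dr'\Big)\le C\varepsilon m\gamma(r).
\]
Let $s_1$ be the larger of $C_0\un u(1)$ and the maximum of $u$ on $\{\Lambda^{-1}\le d\le1\}$. Then $s_1^q\le C\varepsilon m\gamma(1)$, and $E_s\subset B_{1/\Lambda}$ for $s>s_1$. Splitting $T$ at the level $s_1$ and using \eqref{F5}, we get
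\begin{equation}\label{T}
T\le C\varepsilon\tilde v+T_1,\qquad T_1=0\ \text{ outside }B_{1/\Lambda},\qquad\int T_1\le C\Lambda^{-2}m .
\end{equation}

\emph{Step 3: the level sets of $\tilde v$.} In this proof let $F_t=\{\tilde v>t\}$, which is bounded. Put
\[
\mu(t)=|F_t|,\qquad A(t)=\int(\tilde v-t)_+=\langle\tau_{F_t},\tilde g\rangle .
\]
Integrating \eqref{TS} for the pair $(E_s,F_t)$ against $d(s^q)$ shows that
\begin{equation}\label{Q}
Q(t):=\int_{F_t}(\xi+b\tilde v)-A(t)=\frac{n-2}{n}\,t\mu(t)-\frac2nA(t)-\int_{F_t}T\ge0 .
\end{equation}

Let $h_0=h(z)$. In $B_{1/2}$, \eqref{F3} gives $ch_0\le h\le Ch_0\le C\delta_0$ and $|h-h_0|\le Ch_0d$. Put $t_*=CL^n\delta_0$. If this $C$ is large and $\Lambda\ge L$, then $h\le t_*$ in $B_{1/2}$, and $F_{t_*}\subset B_{1/L}$ by \eqref{N2} and \eqref{own}. By \eqref{N1} there is $r_*=r_*(L)>0$ such that $B_{r_*}\subset F_{Lt_*}$, provided that $\Lambda\ge1/r_*$. In particular, by \eqref{m} and \eqref{F1},
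\begin{equation}\label{At}
c_Lm\le A(t_*)\le Cm .
\end{equation}

Put
\[
Y=\int_M\min(h,\tilde v)f,\qquad J=\int_{F_{t_*}}f,
\]
so that $h_0J\le CY$. Since $p\int_{t_*}^{Lt_*}t^{p-1}\mu(t)\,dt\le J$, there is $t_1\in[t_*,Lt_*]$ with $t_1^p\mu(t_1)\le CJ/\log L$. Define the increasing function
\[
\varphi(t)=t^p\ \text{ for }t\le t_1,\qquad\varphi(t)=(t+h_0)^p\ \text{ for }t>t_1,
\]
and let $\Phi(t)=\int_0^t\varphi$. Integrating \eqref{Q} against $d\varphi$, we find
\begin{equation}\label{three}
\langle\xi,f\rangle=\int_0^\infty Q\,d\varphi+\int\big(\Phi(\tilde v)-b\tilde v\varphi(\tilde v)\big)+\int\xi\big(f-\varphi(\tilde v)\big).
\end{equation}

The function $\Phi(t)-bt\varphi(t)$ vanishes for $t\le t_1$. For $t>t_1$ it is at least $bh_0(t+h_0)^p-h_0(t_1+h_0)^p$. So the second term of \eqref{three} is at least
\[
ch_0\int_{F_{t_1}}f-\frac{Ch_0J}{\log L}.
\]
In $F_{t_1}$, the last integrand of \eqref{three} is at least $-C|h-h_0|f\ge-CL^{-1}h_0f$. Outside $F_{t_1}$ we have $\xi\ge\frac a2\tilde v$ by \eqref{T}, and
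\[
\tilde v(v^p-\tilde v^p)\ge c\min(h,\tilde v)f,\qquad\int_{F_{t_1}^c}\tilde v(v^p-\tilde v^p)\ge\langle\tilde v,f-\tilde f\rangle=\langle\tilde g,k\rangle\ge m\,\un k(1).
\]
Altogether,
\[
\langle\xi,f\rangle\ge p\int_0^{t_*}Q\,t^{p-1}dt+\Big(c-\frac{C}{\log L}\Big)Y+\frac a4m\,\un k(1).
\]
We now fix $L$ large. Comparing with \eqref{A} and recalling the choice of $R$, we arrive at
\begin{equation}\label{M}
\int_0^{t_*}Q(t)\,t^{p-1}dt+Y\le Ce(R)=C\min_{1\le r\le R_1}e(r).
\end{equation}

\emph{Step 4: $\tilde v$ dominates $h$.} Let $1\le r\le R_1$, and suppose that $\un h(r)\ge\un{\tilde v}(r)$. Then the superharmonic function $\min(h,\tilde v)$ is at least $cm\gamma(r)$ in $B_r$. The function $\Psi=|B_r|^{-1}G1_{B_r}$ is at most $C\gamma(r)$, by \eqref{F1} and \eqref{F4}. It is harmonic outside $\overline{B_r}$ and tends to zero at infinity. Hence $\min(h,\tilde v)\ge cm\Psi$ in $M$, and
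\[
Y\ge cm\fint_{B_r}u\ge cm\,\un u(r).
\]
But $Y\le Ce(r)\le C\varepsilon m\,\un u(r)$ by \eqref{M} and \eqref{eps}, a contradiction. So $\un h(r)<\un{\tilde v}(r)$, and \eqref{F1} gives
\begin{equation}\label{dom}
\un v(r)\le\fint_{B_r}(\tilde v+h)\le C\un{\tilde v}(r)\qquad\text{for }1\le r\le R_1 .
\end{equation}

\emph{Step 5: improvement of \eqref{boot}.} For $t\le t_*$, \eqref{T} and \eqref{At} give
\[
\int_{F_t}T\le C\varepsilon(A+t\mu)+C_L\Lambda^{-2}A .
\]
Since $\frac2\omega>\frac2{n-2}$, we can fix $\Lambda$ so large that \eqref{Q} implies, for small $\varepsilon$,
\begin{equation}\label{Qlow}
Q(t)\ge c\Big(t\mu(t)-\frac2\omega A(t)\Big)_+\qquad\text{for }t\le t_* .
\end{equation}

Next we check that
\begin{equation}\label{tA}
t^pA(t)\ge c_Le(R)\qquad\text{for }\tfrac12\un{\tilde v}(R_1)\le t\le t_* .
\end{equation}
If $2t=\un{\tilde v}(r)$ for some $r\in[1,R_1]$, then $t^pA(t)\ge t^{p+1}|B_r|\ge ce(r)$, by \eqref{dom} and Lemma \ref{basic}. Otherwise $2t>\un{\tilde v}(1)\ge c\delta_0$, and $t^pA(t)\ge c_L\delta_0^{p+1}|B_1|\ge c_Le(1)$ by \eqref{At} and \eqref{m}. This proves \eqref{tA}.

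Since $A'=-\mu$, inequalities \eqref{M}, \eqref{Qlow} and \eqref{tA} give
\[
\int_{\frac12\un{\tilde v}(R_1)}^{t_*}\Big(-\frac{tA'}{A}-\frac2\omega\Big)_+\frac{dt}{t}\le C_L .
\]
By \eqref{At}, it follows that $A(t)\le C_Lm(\delta_0/t)^{2/\omega}$ on this interval. Take $t=\frac12\un{\tilde v}(r)$ with $2\le r\le R_1$. Then $B_r\subset F_t$, so $A(t)=\langle\tau_{F_t},\tilde g\rangle\ge cmr^2$ by \eqref{F5}. Together with \eqref{dom}, this gives
\[
\un v(r)\le C_L\delta_0r^{-\omega}\qquad\text{for }1\le r\le R_1,
\]
the range $r\le2$ being trivial. We fix $\Gamma=2C_L$ and then $\delta$. By continuity, \eqref{boot} holds for every $R_1$.

\emph{Step 6: conclusion.} Since $\omega(p+1)>\omega q\sigma>n$, we have $e(r)\le C|B_r|\un v(r)^{p+1}\to0$. Let $R_1\to\infty$. Then $R\to\infty$, and $Y\to0$ by \eqref{M}. On the other hand,
\[
\tilde v\ge G(g1_{B_1}),\qquad h\ge G\big((g-C_0^q\un u(d)^q)_+1_{B_R\setminus B_1}\big).
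\]
So $u\le C_0\un u(d)$ outside $B_1$. The argument for \eqref{own} now gives $v\le C\un v(d)$ outside $B_1$, and the proposition follows from \eqref{boot}.
\end{proof}

\section{Proof of theorems}\label{s6}

To prove Theorem \ref{main}, it is enough to find a center $o$ and radii $R_j\to\infty$ such that
\begin{equation}\label{goal}
|B_{R_j}|\max_{\partial B_{R_j}}v^{p+1}\to0 .
\end{equation}
Indeed, \eqref{P1} and Lemma \ref{basic} then give $\D(B_{R_j})\to0$. Apply Proposition \ref{limit}(i) with $z_j=o$, $r_j=1$ and $K_j=R_j$. The limit space is $M$ itself. So $u$ and $v$ are radial about a point $x_0$, and $|B_r(x_0)|$ is proportional to $r^n$. This is the equality case of the Bishop--Gromov theorem, and hence $M$ is isometric to $\R^n$.

Put $\lambda=v^{-1/\beta}$. For $K\ge2$, call $x$ a \emph{$K$-peak} if $\lambda\ge\lambda(x)/2$ in $B_{2K\lambda(x)}(x)$. Call a $K$-peak \emph{good} if there is a bounded open set $\Omega\supset B_{K\lambda(x)}(x)$ with
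\[
\D_K(\Omega;x,\lambda(x))<K^{-1}\theta(x,\lambda(x)).
\]
We prove \eqref{goal} in each of two cases.

\subsection{There is a good $K$-peak for every $K$}
Let $z_j$ be a good $j$-peak and $r_j=\lambda(z_j)$. Proposition \ref{limit}(i) gives a radial limit $(U,V)$ with $\liminf_{r\to\infty}r^\beta V=0$. Choose $R_0\ge\Lambda$ such that
\[
R_0^\beta V(R_0)=\min_{1\le r\le R_0}r^\beta V(r)<\delta .
\]
The convergence is locally uniform, and $U,V$ are positive and nonincreasing. So for large $j$ the rescaling by $R_0r_j$ satisfies \eqref{N1} and \eqref{N2}, with center at a point approximating $x_0$. Proposition \ref{iso} gives \eqref{goal}.

\subsection{For some $K$, no $K$-peak is good}
Fix this $K$ and a center $o$. Constants may now depend on $K$.

If $x,x'$ are $K$-peaks and the balls $B_{K\lambda(x)}(x)$ and $B_{K\lambda(x')}(x')$ meet, then $\frac12\le\lambda(x)/\lambda(x')\le2$. Let $\mathcal P$ be a maximal family of $K$-peaks for which the balls $B_{\lambda(x)}(x)$ are disjoint. It is locally finite, and the balls $B_{K\lambda(x)}(x)$, $x\in\mathcal P$, have bounded overlap.

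We use the doubling argument of \cite{PQS}. If $y$ is not a $K$-peak, we can move by less than $2K\lambda(y)$ and halve $\lambda$. After finitely many such steps we reach a $K$-peak $x'$ with $\lambda(x')\le\lambda(y)$ and $d(y,x')\le4K\lambda(y)$. By the maximality of $\mathcal P$, for every $y\in M$ there is therefore $x\in\mathcal P$ with
\begin{equation}\label{near}
v(y)\le C\big(d(x,y)+\lambda(x)\big)^{-\beta}.
\end{equation}

\begin{lemma}
The family $\mathcal P$ is finite.
\end{lemma}

\begin{proof}
Fix $R>0$. For $R\le\rho\le2R$ put
\[
N(\rho)=\theta(o,R)^{-1}\sum_{x\in\mathcal P\cap B_\rho}\theta(x,\lambda(x)).
\]
A point $x\in\mathcal P\cap B_{2R}$ with $\lambda(x)\le R$ contributes at least $c$ to such a sum, and at most $C$ points of $\mathcal P\cap B_{2R}$ have $\lambda(x)>R$. So it suffices to bound $N(R)$ independently of $R$.

Let $R\le\rho<\rho+4\eta\le2R$ and $N_1=N(\rho+4\eta)-N(\rho)$. The annulus $B_{\rho+4\eta}\setminus B_\rho$ contains at most $C(1+N_1)$ points of $\mathcal P$. So there is $\rho'\in[\rho+2\eta,\rho+3\eta]$ such that $\partial B_{\rho'}$ has distance at least $\ell=c\eta/(1+N_1)$ from $\mathcal P$. By \eqref{near}, $v\le C\ell^{-\beta}$ on $\partial B_{\rho'}$.

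Apply \eqref{P2} to $\Omega=B_{\rho'}$, and use \eqref{near} in the integral. The points $y$ for which $d(x,y)+\lambda(x)\ge\eta$ contribute at most $C\eta^{-n}|B_{2R}|$. For the other points, $x$ lies in the annulus above, and each such $x$ contributes at most
\[
C\int_{B_\eta(x)}\max\big(d(x,y),\lambda(x),\ell\big)^{-n}dy\le C\theta(x,\lambda(x))\log\frac{2\eta}{\ell}.
\]
Hence
\[
\D(B_{\rho'})\le C\theta(o,R)\big(N_1\log(2+N_1)+(R/\eta)^{n_0}\big).
\]

No peak is good. So the sum of $\theta(x,\lambda(x))$ over $x\in\mathcal P\cap B_\rho$ with $K\lambda(x)\le\eta$ is at most $C\D(B_{\rho'})$. For the remaining $x\in\mathcal P\cap B_\rho$, the balls $B_{\eta/K}(x)$ are disjoint and $\theta(x,\lambda(x))\le\theta(x,\eta/K)$. These points contribute at most $C(R/\eta)^n$ to $N(\rho)$. We conclude that, for a constant $C_1$,
\begin{equation}\label{count}
N(\rho)\le C_1N_1\log(2+N_1)+C_1(R/\eta)^{n_0}.
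\end{equation}

Suppose that $N(R)$ is large. Define
\[
\rho_0=R,\qquad\eta_i=R\big(2C_1/N(\rho_i)\big)^{1/n_0},\qquad\rho_{i+1}=\rho_i+4\eta_i .
\]
By \eqref{count}, $N(\rho_{i+1})-N(\rho_i)\ge cN(\rho_i)/\log N(\rho_i)$. Thus $N$ doubles within $C\log N$ steps, and
\[
\sum_i4\eta_i\le CR\sum_{l\ge0}\frac{\log(2^lN(R))}{(2^lN(R))^{1/n_0}}<R .
\]
So the construction never stops, and $N(2R)=\infty$. This contradicts the local finiteness of $\mathcal P$.
\end{proof}

From now on the constants may depend on the solution. By the lemma and \eqref{near}, $v\le Cd^{-\beta}$ in $M$.

Suppose first that $R_j^\beta\un v(R_j)\to0$ for some $R_j\to\infty$. After rescaling by $R_j$, the function $v$ is uniformly Lipschitz near $\partial B_1$ by \eqref{F3}, and its mean over $B_2$ tends to zero by \eqref{F1}. Hence $R_j^\beta\max_{\partial B_{R_j}}v\to0$. Since $\beta(p+1)=n$, this implies \eqref{goal}.

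It remains to exclude that $\un v(r)\ge c_0r^{-\beta}$ for all $r\ge1$. For an integer $j\ge2$, consider the radii $\varrho_i=j^{3i/\alpha}$, $1\le i\le j$, and put $R=j\varrho_j$. The ranges of $s$ in $\D_j(B_R;o,\varrho_i)$ are disjoint, and $\D(B_R)\le C\theta(o,R)$ by \eqref{P1}. So one of these radii, which we call $r_j$, satisfies
\[
\D_j(B_R;o,r_j)\le\frac Cj\,\theta(o,R)\le\frac Cj\,\theta(o,r_j).
\]
Since $r_j\to\infty$, Proposition \ref{limit}(ii) applies with $z_j=o$. The limit satisfies both $V(r)\ge c_0r^{-\beta}$ and $\liminf_{r\to\infty}r^\beta V(r)=0$, a contradiction. This completes the proof of Theorem \ref{main}.\qed

\begin{proof}[Proof of Theorem \ref{four}]
The function $v=-\Delta u$ is nonnegative and $-\Delta v>0$, so $v>0$. Thus $(u,v)$ solves \eqref{sys} with $p=1$ and $q=\frac{n+4}{n-4}$, and \eqref{crit} holds. By Theorem \ref{main}, $M=\R^n$. The formula for $u$ is then the classification of Lin \cite{Lin}.
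\end{proof}

\end{document}
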